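# Resistance of planar random walk paths and diffusion on the Brownian trace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We regard the path of an $n$-step simple random walk on $\mathbb Z^2$ as an electrical network. We prove that its effective resistance metric, divided by the expected resistance between its two ends, is tight, and that every subsequential limit is a resistance metric on the planar Brownian trace which induces the Euclidean topology. Along the same subsequences, simple random walk on the path converges to a diffusion on the Brownian trace.

We also show that the expected resistance of the path exceeds its expected number of cut times by a positive power of $n$.

## 1. Introduction

This paper concerns the large-scale electrical structure of the planar random walk path. Let $S$ be a simple random walk on $\mathbb Z^2$ started at the origin. Write $\mathrm{PATH}[a,b]$ for the graph formed by the vertices and edges used between times $a$ and $b$, each edge being a unit resistor, and let $\mathrm{PATH}_n=\mathrm{PATH}[0,n]$. Non-integer times are rounded down.

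Benjamini, Gurel-Gurevich and Lyons [5] proved that the path of a transient walk is a recurrent graph. Benjamini, Gurel-Gurevich and Schramm [6] made this quantitative by comparing the path with the network of expected crossing numbers. For the planar walk stopped at distance $r$, they bounded the expected conductance from the origin to distance $r/2$ by $O(1/\log\log r)$. Between distances $r/4$ and $r/2$, their comparison gives only a constant.

In dimensions four and higher the path is essentially a line, and both its resistance and the random walk on it are well understood [1, 10, 12]. For graph distance in dimension three, see [32]. The planar problem goes back to [4], and the known results are bounds on exponents [8, 31]. The lower bounds use the cut times of the walk, whose expected number is of order $n^{3/8}$ [18, 19].

These bounds do not reach the bulk of the path, where arbitrarily many strands overlap. Conceivably the bulk conducts so well that it collapses to a point in the scaling limit. We show that no collapse occurs anywhere. Put
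$$r_n=\mathbf E\,R_{\rm eff}(S_0\leftrightarrow S_n;\mathrm{PATH}_n),$$
and, for $s,t\in[0,1]$,
$$X^n_t=\sqrt{2/n}\,S_{nt},\qquad R^n(s,t)=r_n^{-1}R_{\rm eff}(S_{ns}\leftrightarrow S_{nt};\mathrm{PATH}_n).$$
A *resistance metric* is a metric whose restriction to each finite set is the effective resistance of a network on that set [15].

**Theorem 1.** *The pairs $(X^n,R^n)$, linearly interpolated, are tight in the uniform topology. For every subsequential limit $(X,R)$, almost surely,*
$$R(s,t)=0\iff X_s=X_t\qquad\text{for all }s,t\in[0,1].$$
*The function $R$ defines a resistance metric on the Brownian trace $X[0,1]$, and this metric induces the Euclidean topology.*

The proof also shows that the conductance of $\mathrm{PATH}_n$ across any annulus $\{a\sqrt n<|z|<b\sqrt n\}$ is $O(1/r_n)$ in probability. Our next result constructs a diffusion on planar Brownian motion. Let $Y^n$ be simple random walk on $\mathrm{PATH}_n$ started at the origin.

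**Theorem 2.** *Let $a_n=4\pi n r_n/\log n$. Along any subsequence on which $(X^n,R^n)$ converges in law, the process $\sqrt{2/n}\,Y^n_{a_nt}$, $t\ge0$, converges jointly with it. Given $(X,R)$, the limit is a strong Markov process on $X[0,1]$ with continuous paths. It is reversible with respect to the occupation measure of $X$, and it hits any given point of $X[0,1]$ almost surely.*

Finally, cut times do not account for the size of the resistance.

**Theorem 3.** *There are $c,\varepsilon>0$ such that $r_n\ge c\,(n/m)^{3/8+\varepsilon}\,r_m$ for all $n\ge m\ge1$.*

The proofs of Theorems 1 and 3 apply unchanged if each edge has conductance equal to its number of crossings, as in [6].

Sections 3–5 prove the three theorems. They use a topological fact about finite cutsets, Proposition 8, of the kind asked about by Burdzy and Werner (see [7] and [26, Open Problem 4]). We know of no published proof, and give one in Section 6.

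## 2. Open questions

We obtain convergence only along subsequences. The following questions remain open.

- Is the limit in Theorem 1 unique? Is $R$ determined by $X$, and is it conformally covariant?
- Does $\log r_n/\log n$ converge, and to what?

We expect the answers to the questions in the first item to be positive.

## 3. Proof of Theorem 1

### 3.1. Normalization and blocks

For $s,t\in[a,b]$, let $R_{a,b}(s,t)$ be the resistance between $S_s$ and $S_t$ in $\mathrm{PATH}[a,b]$. Set
$$M(a,b)=\max_{a\le s\le t\le b}R_{s,t}(s,t),\qquad \lambda_n=\mathbf E\,M(0,n).$$
We prove Theorem 1 with $\lambda_n$ in place of $r_n$. This suffices, since $r_n\le\lambda_n$, and that version of the theorem gives $\liminf r_n/\lambda_n>0$ by Fatou's lemma.

Rayleigh monotonicity and the triangle inequality give $M(a,c)\le M(a,b)+M(b,c)$. Thus $\lambda_n$ is subadditive. It is also nondecreasing and at least $1$.

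Restart the walk each time the value of $M$ on the current piece reaches $2\lambda_n$. Each piece has $M\le3\lambda_n$, and is completed within $n$ steps with probability at most $1/2$. Hence
$$\mathbf P\big(M(0,n)>3k\lambda_n\big)\le2^{-k},\qquad k\in\mathbb N.\tag{1}$$

Call $n$ *$C$-regular* if $\lambda_m\le C(m/n)^{1/4}\lambda_n$ for all $m\le n$. Let $\omega_n(\varepsilon)$ be the maximum of $M(ns,nt)/\lambda_n$ over subintervals $[s,t]$ of $[0,1]$ of length at most $\varepsilon$. For $C$-regular $n$, (1) and a union bound give
$$\mathbf E\,\omega_n(\varepsilon)^8\le C'\varepsilon,\qquad \varepsilon\ge1/n.\tag{2}$$
Tightness will follow once we know that all large $n$ are regular. To show this we place resistive pieces of path in series.

A *block* is a time interval $J=[a,b]$. Its *shape* is the corresponding piece of path, translated to start at $0$ and rescaled diffusively to the time interval $[0,1]$. A shape $\beta=(\beta^1,\beta^2)$ is *$\kappa$-straight* if
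$$\sup|\beta|<1/\kappa,\qquad \operatorname{dist}\big(\beta[0,\tfrac13],\beta[\tfrac23,1]\big)>\kappa,$$
$$\min_{[1/3,1]}\beta^1>\kappa,\qquad \max_{[0,2/3]}\beta^1<\beta^1(1)-\kappa .$$
Let $[s,t]$ be the middle third of $J$. We say that $J$ is *exposed* in $[u,v]\supset J$ if
$$S[u,s]\cap S[t,v]=\varnothing\quad\text{and}\quad S[s,t]\cap\big(S[u,a]\cup S[b,v]\big)=\varnothing .$$
We use the same terms for continuous paths. Let $Z(J)$ be the resistance in $\mathrm{PATH}[a,b]$ between the sets $S[a,s]$ and $S[t,b]$.

**Lemma 4.** *For every $C$ there is $\kappa>0$ with the following property. For every large $C$-regular $n$ there is $m\in[\kappa n,3n]$ such that, with probability at least $\kappa$, the block $[0,m]$ is $\kappa$-straight and $Z([0,m])\ge\kappa\lambda_n$.*

*Proof.* It is enough to show that every sequence of $C$-regular integers tending to infinity has a subsequence on which some $\kappa$ works.

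By (2), we may assume that $X^n\to X$ in law, jointly with the convergence of $R_{na,nb}(n\,\cdot,n\,\cdot)/\lambda_n$ to a continuous pseudometric $R_I$, for every rational interval $I=[a,b]\subset[0,1]$. If $I'\subset I$, then $R_I\le R_{I'}$ on $I'$. Let $\sigma_I$ and $\tau_I$ be the times at which $X^1$ attains its minimum and maximum on $I$.

We claim that $R_I(\sigma_I,\tau_I)>0$ with positive probability for some $I$. Suppose not, and fix $I=[a,b]$. We use the Hammersley–Welsh decomposition into bridges. Put $u_0=\sigma_I$, and let $u_{i+1}$ be, alternately, the time of the maximum and of the minimum of $X^1$ on $[u_i,b]$.

On $[u_i,u_{i+1}]$ the extremes of $X^1$ are attained only at the endpoints. Approximating this interval from inside by rational intervals gives $R_I(u_i,u_{i+1})=0$. Also $u_i\to b$, because $X^1$ is constant on $[\lim u_i,b]$. Thus $R_I(u_0,b)=0$. Similarly $R_I(a,u_0)=0$, and so $R_I(a,b)=0$. However,
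$$M(0,n)\le2\lambda_n\omega_n(\varepsilon)+\max_{a,b\in\varepsilon\mathbb Z\cap[0,1],\ a\le b}R_{na,nb}(na,nb).$$
Therefore $M(0,n)/\lambda_n\to0$ in probability. These variables have mean $1$ and are uniformly integrable by (1), a contradiction.

Fix $I$ as in the claim. After a reflection, we may assume that $\sigma_I<\tau_I$ on the event in question. The extremes are unique and $R_I$ is continuous. So there are rationals $s<t$ in $I$ and constants $\eta,\eta'>0$ such that, with positive probability:

- $R_I(s,t)>3\eta$ and $X^1_t-X^1_s>3\eta'$;
- $R_I(s,u)<\eta$ for every $u\in I$ with $X^1_u\le X^1_s+\eta'$;
- $R_I(t,u)<\eta$ for every $u\in I$ with $X^1_u\ge X^1_t-\eta'$.

These conditions are open, so they hold for the rescaled walk with probability bounded below.

Send a unit current between $S_{ns}$ and $S_{nt}$ in $\mathrm{PATH}[na,nb]$. The voltage is $1$-Lipschitz in the resistance metric. Truncate it to the middle third of its range and normalize. The resulting function has energy at most $3/(\eta\lambda_n)$. It equals $0$ to the left of the line $\{x^1=X^1_s+\eta'\}$ and $1$ to the right of the line $\{x^1=X^1_t-\eta'\}$. Thus, with probability bounded below, the resistance of $\mathrm{PATH}[ns,nt]$ between these two half-planes is at least $\eta\lambda_n/3$.

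Use such a piece as the middle third of a block. Independently, with probability bounded below, the first third starts far to the left and stays in the left half-plane, and the last third behaves symmetrically. This proves the lemma. ∎

### 3.2. Tightness

We use the following estimate of Lawler [17, Section 3], with the exponent computed in [19]. Start two independent Brownian motions on the unit circle, at distance at least $1$ from each other. With probability at least $ck^{-5/8}$, they are disjoint up to time $k\ge1$, and during that time each visits the unit disc only within distance $1/10$ of its starting point.

Condition on a block $[im,(i+1)m]\subset[0,km]$ having a given $\kappa$-straight shape. In rescaled coordinates, require the past and the future to follow horizontal tubes of width $\kappa/2$, to the left and right respectively, out to distance $10/\kappa$. Then apply Lawler's estimate. These requirements are open, and depend on the shape only through its endpoint. By Donsker's theorem, for $m\ge m_0(k,\kappa)$,
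$$\mathbf P\big(\text{the block is exposed in }[0,km]\ \big|\ \text{its shape}\big)\ge c(\kappa)\,k^{-5/8}.\tag{3}$$

If $J$ is exposed in $[0,N]$, the potential defining $Z(J)$ extends to $\mathrm{PATH}_N$, by $0$ on the past and $1$ on the future, with no additional energy. Suppose that several exposed blocks have middle thirds with disjoint images. Taking the best linear combination of their potentials gives
$$R_{0,N}(0,N)\ge\sum_JZ(J).\tag{4}$$

**Lemma 5.** *There is $C$ such that all large $n$ are $C$-regular.*

*Proof.* The $1$-regular integers are the record times of $\lambda_n/n^{1/4}$. There are infinitely many, since counting cut times gives $\lambda_n\ge cn^{3/8}$ [18, 19].

For a large record time $n$, Lemma 4, (3) and (4) give $\lambda_{3kn}\ge ck^{3/8}\lambda_n$, where $c$ does not depend on $k$. Fix $k$ with $ck^{3/8}>(3k)^{1/4}$. Then every large record time $n$ is followed by another in $(n,3kn]$. Since $\lambda_n$ is nondecreasing, we may take $C=(3k)^{1/4}$. ∎

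Together with (1) and (2), this proves tightness.

### 3.3. Interlude: Facts about planar Brownian motion

An *arm* of $X$ at $z$ is a nontrivial piece of the path which has $z$ as one endpoint and otherwise avoids $z$.

**Lemma 6.** *The following hold almost surely.*

(a) *If two pieces of $X$ intersect, then so do all sufficiently close uniform approximations of any slightly longer pieces.*

(b) *No point $z$ has four arms, on non-overlapping time intervals, that can be divided into two nonempty groups meeting only at $z$.*

*Proof.* (a) It suffices to consider two disjoint rational time intervals. Immediately after first hitting the earlier piece, the later piece makes arbitrarily small loops around the hitting point, with self-crossings that are stable under perturbation. The earlier piece must cross these loops.

(b) By [19], the relevant intersection exponents are
$$\xi(2,2)=35/12,\qquad \xi(1,3)=(13+\sqrt{73})/8 .$$
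Both exceed $5/2$. Fix $\rho>0$ and a point $w$. A point as in (b), lying within $\varepsilon$ of $w$ and with arms of diameter at least $3\rho$, gives four crossings of $\{\varepsilon<|z-w|<\rho\}$ that form two disjoint groups.

Except with probability $o(\varepsilon^3)$, there are at most $\log^2\varepsilon$ crossings before time $1$. For any four of them, Harnack's inequality shows that their parts between radii $2\varepsilon$ and $\rho/2$ have bounded density with respect to four independent rotation-invariant crossings. The event therefore has probability $O(\varepsilon^{5/2})$. Sum over $O(\varepsilon^{-2})$ choices of $w$ in a bounded set, and let $\varepsilon\to0$. ∎

Part (a) also holds for finitely many independent Brownian paths and loops, by the same proof and absolute continuity.

A time $t\in(u,v)$ is a *cut time* of $[u,v]$ if $X[u,t)$, $\{X_t\}$ and $X(t,v]$ are pairwise disjoint.

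**Lemma 7.** *Fix $\kappa>0$. For each $j\ge1$, let $\ell_j\in[\kappa4^{-j},3\cdot4^{-j}]$, and let $\mathcal G_j$ be a set of $\kappa$-straight shapes of Wiener measure at least $\kappa$. Call a block $[i\ell_j,(i+1)\ell_j]$ promising if its shape is in $\mathcal G_j$.*

*Almost surely, for every interval $I$, every neighborhood of every cut time of $I$ contains infinitely many disjoint promising blocks that are exposed in $I$.*

*Proof.* First let $X$ be a Brownian excursion from $0$ to $\infty$ in the upper half-plane $\mathbb H$, and let $I=[0,\infty)$. Every neighborhood of a cut time contains the first cut time $T$ after some rational time, so it suffices to treat such a $T$.

Virág [33] proved that, given the path up to $T$, the future is an excursion from $X_T$ to $\infty$ in the unbounded component of $\mathbb H\setminus X[0,T]$. Write it as the time-changed image of a half-plane excursion $B$ under a conformal map $f$.

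For small $y>0$, let $U$ be the disc with center $iy$ and radius $y/2$. Choose $j$ so that $2^{-j}$ is, within a factor $2$, a small constant multiple of $y|f'(iy)|$. Require the following, in order:

1. $B$ reaches $U$ near its lowest point, while staying in $\{|z|<0.6y\}$.
2. $X$ follows a thin tube to a point near $f(iy)$, arriving from the left at a time in $\ell_j\mathbb Z$.
3. The next block is promising.
4. $X$ leaves to the right and follows a second tube, disjoint from the first, to the image of the top of $U$.
5. $B$ continues upward to distance $3y$ and never returns to $\{|z|\le2y\}$.

By Koebe's distortion theorem, the maps $f|_U$ belong to a compact family, up to similarities. Near $U$, the law of $B$ is comparable to that of Brownian motion. The event therefore has probability at least $c(\kappa)>0$. On it, straightness implies that the block is exposed.

Letting $y\to0$, we find that with probability at least $c(\kappa)$ there are exposed promising blocks in $(T,T+\varepsilon)$ for every $\varepsilon>0$. Since $X_T$ is never revisited, this event depends only on the germ of $B$ at time $0$. By Blumenthal's law it has probability $1$.

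Now let $X$ be planar Brownian motion, and let $t$ be a cut time of $I$. Choose a short rational interval $I_0$ around $t$, so that both halves of $X|_I$ leave a disc containing $X(I_0)$. Blocks sufficiently near $t$ that are exposed in $I_0$ are exposed in $I$.

A translate of $X|_{I_0}$ can be extended to a path from $0$ to $\infty$ in $\mathbb H$ for which $t$ is still a cut time. This remains true under small perturbations of the two extensions. The increments of an excursion on $I_0$ have a law equivalent to Wiener measure, and given these increments, such extensions have positive probability. Failure of the lemma with positive probability would therefore contradict the first part. ∎

The last fact is proved in Section 6.

**Proposition 8.** *Almost surely, every open round annulus contains a Jordan curve that separates its boundary circles and meets $X[0,1]$ in a finite set.*

### 3.4. Proof, continued

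Fix a convergent subsequence. For each $j\ge1$, apply Lemma 4 to $\lfloor4^{-j}n\rfloor$, obtaining a block length $m_{n,j}$. By Lemma 5, one value of $\kappa$ works for all $j$. *Mark* the block $J=[im_{n,j},(i+1)m_{n,j}]$ if it is $\kappa$-straight and $Z(J)\ge\kappa\lambda_{4^{-j}n}$. By subadditivity, a marked block satisfies
$$Z(J)\ge c\,4^{-j}\lambda_n.\tag{5}$$

Pass to a further subsequence on which $m_{n,j}/n\to\ell_j$ for every $j$, and on which the marks converge jointly with $(X^n,R^n)$. By Skorokhod's theorem, we may assume almost sure convergence.

For disjoint limiting blocks, the pairs (shape, mark) are independent of each other and of the remaining increments of $X$. Given $X$, their marks are therefore independent. A block of level $j$ and shape $\beta$ is marked with some probability $g_j(\beta)$, where $\mathbf Eg_j\ge\kappa$.

Apply Lemma 7, with $\kappa/2$, to $\mathcal G_j=\{g_j\ge\kappa/2\}$. Given $X$, an infinite family of disjoint promising blocks almost surely contains a marked one. Using countably many pairs of rational intervals, we conclude that almost surely:

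$(*)$ For every rational interval $I$, every neighborhood of every cut time of $I$ contains a marked block exposed in $I$.

Suppose that $X_s\ne X_t$. By Proposition 8, these points are separated by a Jordan curve $\Gamma$ that avoids $X_0$ and $X_1$ and meets the trace in a finite set. Call a point of this set *two-sided* if it has arms both inside and outside $\Gamma$. Near any other point of the set, the rest of the trace lies on one side of $\Gamma$.

By Lemma 6(b), each two-sided point is visited only once. Let $t_1<\dots<t_k$ be the times of these visits. Choose disjoint rational intervals $I_i$, avoiding $s$ and $t$, such that $t_i$ is a cut time of $I_i$. By $(*)$, choose a marked block $J_i$ exposed in $I_i$. Take it so close to $t_i$ that the image of the interval spanned by $J_i$ and $t_i$ has positive distance from $X([0,1]\setminus I_i)$.

Delete the open middle thirds of the $J_i$. Label the remaining $k+1$ intervals alternately $0$ and $1$, according to the side of $\Gamma$. Intervals with different labels have disjoint images: near the $t_i$ this follows from exposure, and elsewhere from separation by $\Gamma$. Also, the image of each middle third has positive distance from the path outside its block.

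For large $n$, the walk has the same disjointness properties. We can therefore define a function on $\mathrm{PATH}_n$ by using the labels on the remaining intervals, and the potential defining $Z(J_i)$ on each middle third. By (5), its energy is $O(1/\lambda_n)$, with a finite random constant. Hence $R(s,t)>0$.

This function is constant on time neighborhoods of $s$ and of $t$. The energy of a maximum or minimum of functions is at most the sum of their energies. Compactness therefore gives a version for sets: almost surely, whenever $T_0,T_1\subset[0,1]$ are closed and $X(T_0)\cap X(T_1)=\varnothing$,
$$\liminf\lambda_n^{-1}R_{\rm eff}\big(S(nT_0)\leftrightarrow S(nT_1);\mathrm{PATH}_n\big)>0.\tag{6}$$

Conversely, suppose that $X_s=X_t$. By Lemma 6(a), $X^n_{s_n}=X^n_{t_n}$ for some $s_n\to s$ and $t_n\to t$. Thus $R(s,t)=0$.

It follows that $R$ is a metric on $X[0,1]$. The identity map from the Euclidean topology to that of $R$ is continuous, and hence is a homeomorphism by compactness.

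Finally, on a finite set of times with distinct images, $R^n$ is the effective resistance of a network whose conductances are at most $1/R^n$. Passing to a limit of these networks shows that $R$ is a resistance metric. ∎

## 4. Proof of Theorem 2

We use a theorem of Croydon [11, Theorems 1.2 and 7.1]. Suppose that rooted compact resistance metric spaces, with finite measures of full support and continuous maps to $\mathbb R^2$, converge in the spatial Gromov–Hausdorff–Prokhorov topology to another such space. Then the images of their associated reversible Hunt processes converge in law in the Skorokhod topology.

By [14], the number of vertices of $\mathrm{PATH}_{nt}$ is $(1+o(1))\pi nt/\log n$ in probability. The expected number of vertices of $\mathrm{PATH}_n$ of degree less than $4$ is $o(n/\log n)$. Indeed, $S_k$ is a new vertex with probability $O(1/\log k)$. Independently, by recurrence, the probability that one of its four edges is missed in the next $n-k$ steps tends to $0$ as $n-k\to\infty$.

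Give each vertex mass equal to its degree divided by $4\pi n/\log n$. Under this measure, the time of first visit, divided by $n$, is asymptotically uniform on $[0,1]$. By Theorem 1, the correspondence $\{(S_{nt},X_t):0\le t\le1\}$ then gives the required convergence to $(X[0,1],R)$, with its occupation measure and its inclusion in $\mathbb R^2$.

The associated discrete process is simple random walk jumping at rate $a_n$. By the law of large numbers, it may be replaced by $Y^n_{a_nt}$.

The Euclidean jumps tend to zero, so the limit has continuous paths in $\mathbb R^2$. By Theorem 1, they are continuous in the metric $R$ as well. On a compact resistance space of total mass $1$, expected hitting times of points are at most the diameter. ∎

## 5. Proof of Theorem 3

Fix a smooth shape $\beta$ which is $\kappa$-straight for some $\kappa>0$ and has transversal self-crossings
$$\beta(0.3)=\beta(0.55),\qquad \beta(0.45)=\beta(0.7).$$
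Suppose that a block $J$ has shape sufficiently close to $\beta$. Then no block of length at most $|J|/100$ that meets the middle third of $J$ can be exposed in an interval containing $J$.

Call $J$ *good* if its shape is this close to $\beta$ and $Z(J)\ge c_0\lambda_{|J|}$. By (6), applied along subsequences, we can choose $c_0>0$ so that all long blocks are good with probability at least $c_0$.

In a walk of length $100^Ln$, consider the consecutive blocks of length $100^jn$, for each $0\le j<L$. By the first paragraph and the definition of exposure, the middle thirds of distinct good exposed blocks have disjoint images.

Put $b_j=100^{-3j/8}\lambda_{100^jn}$. By (3) and (4), for $n\ge n_0(L)$,
$$b_L\ge c\sum_{j<L}b_j,$$
where $c\in(0,1)$ does not depend on $L$. The same inequality for smaller $L$ gives $b_j\ge cb_0$. Hence $b_L\ge c^2Lb_0$.

Fix $L$ with $c^2L\ge2$ and iterate. The theorem follows because $\lambda_n$ is nondecreasing and $r_n\asymp\lambda_n$. ∎

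## 6. Cutting the Brownian path

We prove Proposition 8 by contradiction. If it fails, we show that Brownian barriers, reinforced by a weak loop soup, survive the removal of sparse random squares at all scales. This is an enhancement argument in the manner of Aizenman and Grimmett [2]. The Gaussian free field shows that such survival is impossible.

Loop soups [22] are normalized so that intensity $1/2$ corresponds to the free field. Events asserting the existence of a path are analytic, and hence universally measurable. For Russo's formula and the FKG inequality for Poisson processes, see [16].

### 6.1. Construction

It suffices to prove that, for fixed distinct $u,v\ne0$, almost surely some path from $u$ to $v$ in the disc $D(u,2|u-v|)$ meets $X[0,1]$ in a finite set. Chaining such paths between rational points gives a closed path around any annulus, and its image contains the required Jordan curve. Assume that the statement fails for some $u,v$.

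Write $D_t=D(0,t)$, $A_-=\{\|z\|_\infty\le6\}$ and $A_+=\{\|z\|_\infty\ge7\}$. A set *seals* if every path from $A_-$ to $A_+$ meets it in infinitely many points. A *strand* is a Brownian motion from a given point of $\partial D_5$, stopped on $\partial D_{12}$ and conditioned to exit at a given point.

Every strand seals with probability at least some $\pi_0>0$. To see this, put $\rho=|u-v|$. Points are polar, so for some $a>0$ the following has positive probability: every path in $\overline D(u,\rho)$ from $D(u,a)$ to $D(v,a)$ meets $X[0,1]$ in infinitely many points, and the same holds for all translates of $X[0,1]$ by at most $a$.

Cover $\{\|z\|_\infty=6.5\}$ by finitely many discs $D(u_i,\varepsilon a)$ centered on it. Cover each circle $\partial D(u_i,\varepsilon\rho)$ by finitely many discs of radius $\varepsilon a$ centered on it. This gives finitely many similar copies of the event above, which together imply sealing. For small $\varepsilon$, a Brownian motion realizes them successively before leaving $D_{11}$ with positive probability. Harnack's inequality transfers this bound to all strands.

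Fix $\delta=100^{-4}/4$, and fix $K$ with $(1-\pi_0)^K\le\delta/2$.

The *squares of generation $j$* are the closed squares of the grid $100^{-j}\mathbb Z^2$. Given $n$, $\alpha$ and $q$, define two independent random sets:

- $W$ is the union of $K$ independent strands and of the loops of diameter at least $100^{-n}$ in an independent soup of intensity $\alpha$ in $D_{12}$.
- $H$ is the union of the *holes*. Each square of generation $0,\dots,n$ is independently a hole with probability $q$.

### 6.2. Sparse holes destroy barriers

**Lemma 9.** *Let $\alpha\le1/2$ and $q>0$. For large $n$, the endpoints of the strands can be chosen so that $\mathbf P(W\setminus H\text{ seals})\le0.7$.*

The exchange of Gaussian and Bernoulli variables below is inspired by [13].

*Proof.* Let $\Lambda$ and $T$ be the squares with center $(0,6)$ and sides $40$ and $4$. Take a mesh $h=100^{-m}$ with $m>n$. On $\Lambda\cap h\mathbb Z^2$, consider a random walk loop soup of intensity $1/2$, and an independent Poisson process of boundary excursions with intensity a suitable constant times $a^2$.

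By [23] and [3, Proposition 2.4], these can be coupled with a discrete Gaussian free field $\phi$ with boundary value $a$, so that $\phi>0$ on every cluster of loops and excursions that contains an excursion.

The number of excursions hitting $D_5$ is Poisson with mean at least $ca^2$, and each continues as a simple random walk. Fix $a$ so that, for all small $h$, the following event $F$ has probability at least $0.9$: at least $K$ excursions hit $D_5$, and some excursion crosses $T$ vertically.

Choose a smooth $\psi\ge0$, supported in $[-2/3,2/3]^2$ and invariant under quarter turns, whose integer translates sum to $1$. For $v=(j,x)$, with $0\le j\le n$ and $x\in T\cap100^{-j}\mathbb Z^2$, put $\psi_v(z)=\psi(100^j(z-x))$. Then $\sum_v\psi_v=n+1$ on $T$.

If $f_j=\sum_xc_{j,x}\psi_{j,x}$, then on the lattice
$$\|f_j\|_2\le C100^{-j}h^{-1}\|c_j\|_2,\qquad \|\Delta f_j\|_2\le C100^jh\,\|c_j\|_2 .$$
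So the Dirichlet product of $f_i$ and $f_j$ is at most $C100^{-|i-j|}\|c_i\|_2\|c_j\|_2$ in absolute value. Consequently $\sum c_v\psi_v$ has energy at most $C\sum c_v^2$.

Let $G$ be the covariance of $\phi$. By duality, $G-\gamma^2\sum\psi_v\otimes\psi_v$ is positive semidefinite for an absolute constant $\gamma>0$. We may therefore write
$$\phi=a+\chi+\gamma\sum_v\xi_v\psi_v,$$
where the $\xi_v$ are independent standard normals and $\chi$ is an independent centered Gaussian field.

Independently of all this, give each square four Bernoulli$(q/4)$ variables, one per corner. Couple them with the holes so that a square is a hole whenever one of its variables equals $1$. *Select* $v$ if all four variables at $v$ equal $1$. Selections are independent, with probability $q'=(q/4)^4$. The union $H'$ of the supports of the selected $\psi_v$ lies in the interior of $H$.

Choose $\sigma>1$ close to $1$, and then $\theta>0$ small, so that the $N(-\theta,\sigma^2)$ density is everywhere at least $1-q'$ times the standard normal density. By changing $\xi_v$ only at selected $v$, we obtain independent $N(-\theta,\sigma^2)$ variables. The modified field agrees with $\phi$ off $H'$. On $T$ it equals
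$$a-\gamma\theta(n+1)+\tilde\phi,$$
where $\tilde\phi$ is centered Gaussian with covariance $G+\gamma^2(\sigma^2-1)\sum\psi_v\otimes\psi_v$.

A horizontal crossing of $T$ with $\tilde\phi>0$ and a vertical crossing with $\tilde\phi<0$ are incompatible, and equally likely. Each has probability at most $1/2$. Fix $n$ with $\gamma\theta(n+1)\ge a$. On $F$, a horizontal crossing of $T$ by loops and excursions meets an excursion, so $\phi>0$ along it. Hence
$$\mathbf P\big(F,\ \text{the loops and excursions cross }T\setminus H'\text{ horizontally}\big)\le1/2.\tag{7}$$

Let $h\to0$ along a subsequence. The first passages of $K$ excursions from $D_5$ to $\partial D_{12}$ converge to $K$ strands with random endpoints; if there are fewer than $K$, we add independent walks. By [21], the finitely many Brownian loops of $W$ can be uniformly approximated by loops of the discrete soup.

If $W\setminus H$ seals, then $W\setminus\operatorname{int}H$ contains a continuum crossing $[-3,3]\times[6,7]$ horizontally. Cover it by finitely many short pieces of the paths, all at positive distance from $H'$. By Lemma 6(a), on $F$ the crossing in (7) occurs for small $h$. The probability of sealing, averaged over the endpoints, is thus at most $0.6$. ∎

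### 6.3. Thinning a bounded number of strands

Let $\mathrm{Circ}$ be the event that some closed path in $D_3\setminus\overline D_2$ winds around $0$ and meets $W$ in a finite set.

**Lemma 10.** *There are $\alpha_0\in(0,1/2]$ and $\varepsilon>0$ such that the following holds for all $n$, all $\alpha\le\alpha_0$, and any family of at most $K$ strands. If an event $E$ is decreasing in the set $W$, then*
$$\mathbf P(E)\le\delta+\varepsilon^{-1}\mathbf P(E\cap\mathrm{Circ}).$$

*Proof.* Consider the successive passages of the strands from $\overline D_3$ to $\partial D_4$, and condition on their remaining parts. By [28, Theorem 1.1] and conformal invariance, the trace of each passage can be sampled as follows. Take a radial $\mathrm{SLE}_2$ arc $\eta_i$ between its endpoints, and add the loops that meet it from an independent soup of intensity $1$ in $D_4$.

Let $\mathcal L$ be a soup of intensity $\alpha_0$, with no diameter cutoff. Let $g(\eta)$ be the probability of $\mathrm{Circ}$ given the arcs, when all loops of $\mathcal L$ in $D_{12}$ are used in $W$. Both $E$ and $\mathrm{Circ}$ decrease with the soups, so conditional FKG gives
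$$\mathbf P(E)\le\mathbf P\big(g(\eta)<\varepsilon\big)+\varepsilon^{-1}\mathbf P(E\cap\mathrm{Circ}).$$
By Harnack's inequality, changing the endpoints of the strands changes the law of the arcs by a bounded density. It therefore suffices to prove that $g(\eta)>0$ almost surely.

*Step 1: circuits.* For a square $Q$ of side $s$, let $tQ$ be its concentric dilate. Let $G(Q)$ be the event that:

- no loop of $\mathcal L$ with diameter in $(s,2s]$ meets $2Q$; and
- some circuit around $Q$ in $1.1Q\setminus Q$ avoids all loops of $\mathcal L$ of diameter at most $s$.

This event is decreasing and depends only on the loops in $6Q$. By the standard comparison with fractal percolation [9, 24, 30], $\mathbf P(G(Q))\ge1-\theta$, where $\theta\to0$ as $\alpha_0\to0$.

*Step 2: crossing one arc.* Add to a chordal $\mathrm{SLE}_2$ the loops that meet it from a soup of intensity $1$ in $\mathbb H$. The filled union has the law of a filled Brownian excursion [20, 22]. Its two boundary curves are $\mathrm{SLE}_{8/3}(2/3)$ curves [20], and they meet in a set of Hausdorff dimension $3/4$ [17, 25].

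Away from their endpoints, these curves are locally absolutely continuous with respect to $\mathrm{SLE}_{8/3}$. By [27], the Riemann maps of the left and right complementary domains are therefore locally Hölder there. Follow hyperbolic geodesics to a common boundary point $x$. In each domain we get a chain of touching dyadic Whitney squares converging to $x$, whose $i$th square has side $s_i\le\min(1,Ce^{-ci})$.

With positive probability, there is a compact set $\mathcal E$ of such points, of dimension greater than a fixed $\gamma>0$, for which $c$, $C$ and the two initial squares have fixed deterministic values. Condition on this configuration. For $x\in\mathcal E$, let $A_x$ be the intersection of the events $G(Q)$ over the first $N$ squares of both chains and all their dyadic ancestors of side at most $1$.

For $t\le1$, only $O(\log(2/t))$ of these events involve loops not contained in $D(x,t/2)$. To check this, note that after $O(\log(2/t))$ steps the chains stay within $t/10$ of $x$. The later squares thus contribute $O(1)$ such ancestors in each of $O(\log(2/t))$ generations. The first $i$ squares have $O(i)$ ancestors altogether, since the number of side $s$ is
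$$O\Big(1+\sum_{k\le i,\ s_k\le s}s_k/s\Big)$$
and only $O(i)$ generations occur.

Independence and FKG now give
$$\mathbf P(A_x\cap A_y)\le C|x-y|^{-C\theta}\,\mathbf P(A_x)\mathbf P(A_y).$$
Fix $\alpha_0$ so small that $C\theta<\gamma$. Apply the second moment method to $\int\mathbf 1_{A_x}/\mathbf P(A_x)\,d\nu(x)$, where $\nu$ is a Frostman measure on $\mathcal E$. It shows that some $A_x$ occurs with probability bounded below uniformly in $N$.

By König's lemma, with positive probability all the events hold along two infinite chains with a common limit. Circuits around touching Whitney squares intersect. We obtain a path that crosses the $\mathrm{SLE}_2$ at one point and otherwise avoids it, its attached loops, and the loops of $\mathcal L$ of diameter at most $1$.

*Step 3: density.* Given an arc $\eta$, call an open set $V$ *passable* if, with positive probability, it contains a path of the following kind. The path crosses $\eta$ at a single point. Elsewhere it avoids $\eta$, the loops of $\mathcal L$ contained in $V$, and the attached loops contained in $V$. Call a point of $\eta$ a *gate* if it has arbitrarily small passable neighborhoods.

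Being a gate is a local, conformally invariant property of the arc. By Step 2 and a countable covering, chordal $\mathrm{SLE}_2$ has a gate with positive probability. By scaling and Blumenthal's law, it almost surely has gates arbitrarily near its start. The domain Markov property then shows that gates are dense. The same holds for radial $\mathrm{SLE}_2$, by local absolute continuity [29].

Also, $\eta_i\cap\eta_j$ is nowhere dense in $\eta_i$ when $i\ne j$, since points are polar for Brownian motion.

*Step 4: gluing.* Fix the arcs and let $\eta_*$ be their union. Let $U\subset D_3$ be connected and open. For $x,y\in U\setminus\eta_*$, write $x\sim y$ if any two neighborhoods of $x$ and $y$ are joined, with positive probability, by a path in $U$ meeting $W$ in a finite set.

Any family of loops of finite intensity is absent with positive probability. So Step 1 gives, with positive probability, a circuit avoiding $W$ around any small square away from $\eta_*$. By FKG, $\sim$ is transitive, and it holds within each component of $U\setminus\eta_*$.

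We show by induction on the number of arcs meeting $U$ that there is only one class. If $\eta_i$ meets $U$, the induction hypothesis applies to each component of $U\setminus\eta_i$. Each point of $\eta_i\cap U$ has a neighborhood in $U$ which $\eta_i$ divides into two sides. This neighborhood contains a gate lying on no other arc, so the two sides are in the same class. The class is thus locally constant on $U$, and hence constant.

Apply this in a cyclic chain of small discs along $\partial D_{2.5}$, and join the paths by small circuits. FKG gives $g(\eta)>0$. ∎

### 6.4. Proof of Proposition 8

For $u\in[0,1]$, let $p_n(u)$ be the probability that $W\setminus H$ seals when the parameters are $n$, $u\alpha_0$ and $uq$. We prove that, for a sufficiently small $q>0$,
$$p_n(u)\ge1-\delta\quad\text{for all }n,\ u\text{ and all endpoints of the strands}.\tag{8}$$
At $u=1$ this contradicts Lemma 9. We use induction on $n$.

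Add $A_-$ and $A_+$ to $H$, as unions of holes of generation $0$. This does not affect sealing. Call a path *free* if it meets $W\setminus H$ in a finite set.

Let $Q$ be a square of generation $j\in[1,n]$ in the closed annulus between $A_-$ and $A_+$. A superscript $Q$ denotes the image under the scaling and translation taking $[0,1]^2$ to $Q$. Let $H_Q$ be the union of the holes of generation less than $j$. Define:

- $\mathrm{Arm}(Q)$: there are free paths to $\overline D_2^{\,Q}$ from both $A_-$ and $A_+$.
- $\mathrm{Sep}(Q)$: every free path from $A_-$ to $A_+$ meets $D_2^Q\setminus H_Q$.
- $\mathrm{Seal}(Q)$: every path from $A_-^Q$ to $A_+^Q$ meets $W$ in infinitely many points outside the holes of generation at least $j$.
- $\mathrm{Circ}(Q)$: the event $\mathrm{Circ}$, for the annulus between $D_2^Q$ and $D_3^Q$.
- $\mathrm{Piv}(Q)=\mathrm{Arm}(Q)\cap\mathrm{Sep}(Q)$.

If $Q$ is pivotal for sealing, then $\mathrm{Piv}(Q)$ holds. Both $\mathrm{Arm}$ and $\mathrm{Sep}$ pass from a square to its parent. We need two further implications:
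$$\mathrm{Arm}(Q)\cap\mathrm{Circ}(Q)\ \Longrightarrow\ W\setminus H\text{ does not seal},\tag{9}$$
$$\mathrm{Sep}(Q)\cap\mathrm{Seal}(Q)\ \Longrightarrow\ \mathrm{Arm}(Q)\text{ fails and }W\setminus H\text{ seals}.\tag{10}$$

For (9), join the two free paths by the circuit.

For (10), let $B=([-7,7]^2)^Q$. The squares of generation $j-1$ that meet $B$ have a common point in $B$, so $H_Q\cap B$ is path-connected. On $\mathrm{Seal}(Q)$, each of the two paths in $\mathrm{Arm}(Q)$ must meet $H_Q\cap B$ no later than its first visit to $A_-^Q$. Joining them through $H_Q\cap B$ contradicts $\mathrm{Sep}(Q)$. Thus $\mathrm{Arm}(Q)$ fails. By $\mathrm{Sep}(Q)$, there is then no free path from $A_-$ to $A_+$.

The *$Q$-strands* are the successive passages from $\overline D_5^{\,Q}$ to $\partial D_{12}^Q$ made by the paths and loops of $W$. Let $\mathcal F_Q$ reveal everything except these passages and the loops and holes contained in $D_{12}^Q$.

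By the Markov property of Brownian motion and of the loop measure, the hidden objects form a rescaled copy of our model, with $n-j$ in place of $n$ and a known number of strands. The diameter cutoff does not interfere, since any loop with a $Q$-strand exceeds it. By induction,
$$\mathbf P\big(\mathrm{Seal}(Q)\mid\mathcal F_Q\big)\ge1-\delta\quad\text{if there are at least $K$ such strands.}\tag{11}$$

Consider the loops in $D_{13}^Q$ having at least $K$ $Q$-strands. Their total loop measure is finite, positive and independent of $Q$. Any loop belongs to boundedly many of these families. Let $\ell_Q$ be an independent sample from the normalized measure on this family, and put
$$a(Q)=\mathbf P(\mathrm{Piv}(Q)),$$
$$b(Q)=\mathbf P\big(W\setminus H\text{ does not seal, but }(W\cup\ell_Q)\setminus H\text{ seals}\big).$$
Russo's formula gives
$$p_n'(u)\ge c\sum_Qb(Q)-q\Big(C+\sum_Qa(Q)\Big),\tag{12}$$
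with constants independent of $n$, $u$, $q$ and the endpoints.

Let $Q$ have generation at least $3$, with parent $Q'$ and grandparent $Q''$. We claim that
$$a(Q)\le2\delta\,a(Q'')+\varepsilon^{-1}b(Q').\tag{13}$$
Let $\mathrm{Seal}^+$ be the event that $\mathrm{Seal}(Q')$ holds after adding $\ell_{Q'}$. Since $D_{12}^{Q'}\subset D_2^{Q''}$, the event $\mathrm{Piv}(Q'')$ is $\mathcal F_{Q'}$-measurable. The added loop supplies $K$ strands, so as in (11),
$$\mathbf P\big(\mathrm{Piv}(Q'')\setminus\mathrm{Seal}^+\big)\le\delta\,a(Q'').$$

Next, the event
$$F=\mathrm{Piv}(Q'')\cap\mathrm{Sep}(Q')\cap\mathrm{Seal}^+$$
is determined by $\mathcal F_Q$ and $\ell_{Q'}$. Condition on these. If there are at least $K$ $Q$-strands, then (10) and (11) bound the conditional probability of $\mathrm{Piv}(Q)$ by $\delta$. Otherwise, condition also on the holes, and apply Lemma 10 to the decreasing event $\mathrm{Arm}(Q)$. Together these cases give
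$$\mathbf P\big(F\cap\mathrm{Piv}(Q)\big)\le\delta\,a(Q'')+\varepsilon^{-1}\mathbf P\big(F\cap\mathrm{Arm}(Q)\cap\mathrm{Circ}(Q)\big).$$
On the last event, $W\setminus H$ does not seal, by (9). It seals after $\ell_{Q'}$ is added, by (10) applied to $Q'$. This proves (13).

Each square has $100^4$ grandchildren, and $2\delta\cdot100^4=1/2$. Summing (13) therefore gives
$$\sum_Qa(Q)\le C+C\sum_Qb(Q).$$
For $n\le2$ this inequality is immediate, which starts the induction.

Choose $q$ small, independently of $n$. Then (12) gives $p_n'(u)\ge-\delta/2$. Since $p_n(0)\ge1-\delta/2$ by the choice of $K$, we obtain (8). This completes the proof of Proposition 8. ∎

## References

1. A. Adhikari, I. Okada and D. Shiraishi. Graph distance and effective resistance of the random walk trace in four and five dimensions. arXiv:2608.23135.
2. M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* **63** (1991).
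3. J. Aru, T. Lupu and A. Sepúlveda. The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. *Comm. Math. Phys.* **375** (2020).
4. J. Banavar, A. B. Harris and J. Koplik. Resistance of random walks. *Phys. Rev. Lett.* **51** (1983).
5. I. Benjamini, O. Gurel-Gurevich and R. Lyons. Recurrence of random walk traces. *Ann. Probab.* **35** (2007).
6. I. Benjamini, O. Gurel-Gurevich and O. Schramm. Cutpoints and resistance of random walk paths. *Ann. Probab.* **39** (2011).
7. K. Burdzy. My favorite open problems. University of Washington web page.
8. K. Burdzy and G. Lawler. Rigorous exponent inequalities for random walks. *J. Phys. A* **23** (1990).
9. J. Chayes, L. Chayes and R. Durrett. Connectivity properties of Mandelbrot's percolation process. *Probab. Theory Related Fields* **77** (1988).
10. D. Croydon. Random walk on the range of random walk. *J. Stat. Phys.* **136** (2009).
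11. D. Croydon. Scaling limits of stochastic processes associated with resistance forms. *Ann. Inst. H. Poincaré Probab. Stat.* **54** (2018).
12. D. Croydon and D. Shiraishi. Scaling limit for random walk on the range of random walk in four dimensions. *Ann. Inst. H. Poincaré Probab. Stat.* **59** (2023).
13. H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo and A. Yadin. Existence of phase transition for percolation using the Gaussian free field. *Duke Math. J.* **169** (2020).
14. A. Dvoretzky and P. Erdős. Some problems on random walk in space. *Proc. Second Berkeley Symposium* (1951).
15. J. Kigami. *Analysis on Fractals.* Cambridge Univ. Press, 2001.
16. G. Last and M. Penrose. *Lectures on the Poisson Process.* Cambridge Univ. Press, 2018.
17. G. Lawler. Hausdorff dimension of cut points for Brownian motion. *Electron. J. Probab.* **1** (1996).
18. G. Lawler. Cut times for simple random walk. *Electron. J. Probab.* **1** (1996).
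19. G. Lawler, O. Schramm and W. Werner. Values of Brownian intersection exponents II: Plane exponents. *Acta Math.* **187** (2001).
20. G. Lawler, O. Schramm and W. Werner. Conformal restriction: the chordal case. *J. Amer. Math. Soc.* **16** (2003).
21. G. Lawler and J. Trujillo Ferreras. Random walk loop soup. *Trans. Amer. Math. Soc.* **359** (2007).
22. G. Lawler and W. Werner. The Brownian loop soup. *Probab. Theory Related Fields* **128** (2004).
23. T. Lupu. From loop clusters and random interlacements to the free field. *Ann. Probab.* **44** (2016).
24. R. Meester. Connectivity in fractal percolation. *J. Theoret. Probab.* **5** (1992).
25. J. Miller and H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. *Probab. Theory Related Fields* **167** (2017).
26. P. Mörters and Y. Peres. *Brownian Motion.* Cambridge Univ. Press, 2010.
27. S. Rohde and O. Schramm. Basic properties of SLE. *Ann. of Math.* **161** (2005).
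28. A. Sapozhnikov and D. Shiraishi. On Brownian motion, simple paths, and loops. *Probab. Theory Related Fields* **172** (2018).
29. O. Schramm and D. Wilson. SLE coordinate changes. *New York J. Math.* **11** (2005).
30. S. Sheffield and W. Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. *Ann. of Math.* **176** (2012).
31. D. Shiraishi. Random walk on non-intersecting two-sided random walk trace is subdiffusive in low dimensions. *Trans. Amer. Math. Soc.* **370** (2018).
32. D. Shiraishi. Graph distance and percolation dimension of three-dimensional Brownian motion. arXiv:2610.32137.
33. B. Virág. Brownian beads. *Probab. Theory Related Fields* **127** (2003).
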